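\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newcommand{\codim}{\operatorname{codim}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{The growth of Betti numbers of Fano manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the largest total Betti number of a complex Fano manifold of dimension $n$ is $\exp(n^{2+o(1)})$. For Fano manifolds that are K\"ahler--Einstein or have Picard number one, it is $\exp(\Theta(n\log n))$.
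\end{abstract}

\maketitle

\section{Introduction}

Mori's Bend-and-Break, whose optimal form was found in \cite{JLR25}, leads to the boundedness of Fano manifolds in each dimension \cite{Nadel91, Campana92, KMM92}. In particular the total Betti number $b(X)=\sum_i b_i(X)$ of a complex Fano $n$-fold is bounded in terms of $n$. The estimate that comes out of \cite{KMM92} is doubly exponential in $n$, whereas Fano hypersurfaces only reach about $n^n$. Our main goal is to determine the true rate of growth.

\begin{theorem}\label{theo:main}
Let $n\geq 3$. As $X$ ranges over the complex Fano manifolds of dimension $n$,
$$\tfrac{1}{16}\cdot 3^{n^2/6}\ \leq\ \max_X\, b(X)\ \leq\ (n+1)^{9n^2}.$$
\end{theorem}

Thus $\max b(X)=\exp(n^{2+o(1)})$. The result falls short of the exact order, since the logarithms of the two bounds differ by a factor of order $\log n$. We remove this factor only for complete intersections in toric manifolds. We also obtain nothing close to the expected linear bound on $b_2$.

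The key technical statement (Proposition \ref{prop:trees}) says that every nonzero effective divisor is detected by a component of a connected rational curve that passes through a prescribed point and has anticanonical degree at most $n+1$. This is the constant of Bend-and-Break, and it is optimal on $\PP^n$. We prove it by showing that a descendant Gromov--Witten invariant is positive. The idea of working at a general point, where all rational curves are free, goes back to Koll\'ar and Ruan. We understand that point descendants also enter the recent proof of the generalized Mukai conjecture \cite{OpenAI26}, although we do not use that work.

We then pass to Betti numbers through an estimate on the anticanonical degree, which we prove in full as an intermediate step. It combines Ou's generic nefness theorem \cite{Ou23} with a jet argument in the spirit of \cite{RC00}. The examples are hypersurfaces in towers of projective bundles, of the kind used by Batyrev and Debarre to construct toric Fano manifolds of large degree \cite[Chapter 5]{Debarre01}. Weighted hypersurfaces with rapidly growing weights are used to construct extreme singular varieties in \cite{ETW22}.

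\subsection{Special classes of Fano manifolds}
The examples in Theorem \ref{theo:main} are hypersurfaces in toric manifolds. In this setting an exponent of order $n^2$ is optimal.

\begin{theorem}\label{theo:toric}
Let $Z$ be a smooth projective toric variety of dimension $N$. Let $X\subset Z$ be a smooth connected complete intersection of nef divisors $E_1,\dots,E_{N-n}$, of dimension $n\geq 3$, and suppose that $-K_Z-\sum E_i$ is ample. Then
$$b(X)\leq (n+1)^{6n}\,N!\,8^{N^2}.$$
\end{theorem}

For two other natural classes the growth is much slower.

\begin{theorem}\label{theo:KE}
Let $X$ be a complex Fano manifold of dimension $n\geq 3$ which is K\"ahler--Einstein or has Picard number one. Then $b(X)\leq (n+1)^{8n}$. In each dimension $n\geq3$ there is a Fano manifold with both properties and with $b(X)\geq n^n$.
\end{theorem}

\section{Growing trees: connected curves of low degree}

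Throughout, $X$ is a complex Fano manifold of dimension $n\geq3$ and $L=-K_X$. The \emph{degree} of a curve is its $L$-degree. A \emph{tree} is a genus zero stable map to $X$, and its \emph{components} are the images of the non-contracted components of the domain.

For a closed subset $S\subset X$ and an integer $e\geq0$, let $V_e(S)$ be the union of $S$ and the images of all trees of degree at most $e$ which meet $S$. This set is closed, since the moduli stack of trees of bounded degree is proper. Gluing trees gives $V_e(V_j(S))\subset V_{e+j}(S)$.

We write $\langle\cdots\rangle_\beta$ for genus zero Gromov--Witten invariants. The insertion $\tau_a(\pt)$ stands for $\psi^a\ev_1^*[\pt]$, where $\psi$ is the cotangent line at the first marked point. See \cite[Chapters 7 and 10]{CK99} for their basic properties.

\begin{lemma}\label{lem:positive}
Let $B\subset X$ be an irreducible subvariety of codimension $c\geq1$ such that
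\begin{equation}\label{eq:noexcess}
\dim V_e(B)\leq \dim B+e-1\qquad\text{for all } e\geq1.
\end{equation}
Let $\beta$ be the class of a very free rational curve meeting $B$. Set $d=L\cdot\beta$ and $a=d-c-1$. Then $\langle\tau_a(\pt),[B]\rangle_\beta>0$.
\end{lemma}

\begin{proof}
Note that $a\geq0$ because $d\geq n+1$. We choose a general point $x\in X$. It has the following properties.
\begin{enumerate}
\item Every non-constant map $\PP^1\to X$ of degree at most $d$ through $x$ is free \cite[II.3.11]{Kollar}. In particular it has degree at least $2$.
\item For $0\leq e\leq d$, we have $x\notin V_e(B)$ unless $V_e(B)=X$. In particular $x\notin B$.
\item For $1\leq d_0\leq d$ and $0\leq e\leq d$, the maps $f:\PP^1\to X$ of degree $d_0$ with $f(\infty)=x$ and $f(0)\in V_e(B)$ form a family of dimension at most $d_0-\codim V_e(B)$.
\item There is a map $f:\PP^1\to X$ of class $\beta$ with $f(\infty)=x$ and $f(0)\in B$.
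\end{enumerate}
For (3), recall that free maps of degree $d_0$ form a smooth scheme of dimension $d_0+n$ on which evaluation at $0$ is smooth. The family in question is the general fiber of evaluation at $\infty$ on the preimage of $V_e(B)$. For (4), deform the given very free curve while fixing one of its points on $B$.

Let $W\subset\Mbar_{0,2}(X,\beta)$ be the closed substack of maps $f:(C,p_1,p_2)\to X$ with $f(p_1)=x$ and $f(p_2)\in B$. The refined intersection of the virtual class with $\{x\}\times B\subset X\times X$ is a class $\zeta\in A_a(W)_\QQ$, and our invariant is $\int_\zeta\psi^a$.

Let $W^\circ\subset W$ be the open substack where $C$ is irreducible. By (1), the moduli stack is unobstructed along $W^\circ$. By (3) and (4), the intersection is proper and nonempty there. Hence
\begin{equation}\label{eq:zeta}
\zeta=\sum_i m_i[\overline{W_i}]+\zeta',
\end{equation}
where the $W_i$ are the components of $W^\circ$, every $m_i$ is positive, and $\zeta'$ is supported on $W\setminus W^\circ$. We will show that $\psi$ is semiample, that it is big on each $\overline{W_i}$, and that $\psi^a$ kills $\zeta'$.

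Call the component $C_0\subset C$ containing $p_1$ the \emph{root}, and call the connected components of $\overline{C\setminus C_0}$ the \emph{tails}. A tail carries at most one marked point, so by stability it has positive degree. Embed $X$ in a projective space $\PP^s$ so that $x=[1:0:\cdots:0]$, and let $k$ be the degree of $\beta$ in this embedding.

A non-constant section $t\in H^0(C,\OO_C(p_1))$ defines a map $C\to\PP^1$. This map identifies $(C_0,p_1)$ with $(\PP^1,\infty)$ and contracts the tails to points $t_j\in\mathbb{A}^1$. The choices of $t$ form a torsor over $W$ under the group of affine transformations. Take coprime polynomials defining $f|_{C_0}$ and multiply them by $\prod_j(t-t_j)^{k_j}$, where $k_j$ is the degree in $\PP^s$ of the $j$-th tail. The resulting tuple $[P_0:\cdots:P_s]$ depends algebraically on $(f,t)$, by Givental's Main Lemma (\cite{Givental96}; see also \cite[Lemma 2.6]{LLY97}).

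Since $f(p_1)=x$, we can scale the tuple so that $P_0$ is monic of degree $k$, and then $\deg P_i<k$ for $i>0$. There is a unique translate of $t$ for which the coefficient of $t^{k-1}$ in $P_0$ vanishes. With these normalizations, the coefficients of $t^{k-j}$ in the $P_i$ are sections of $\psi^{\otimes j}$ for $1\leq j\leq k$.

These sections have no common zero. At such a zero the root would be contracted and would meet a single tail. Since $x\notin B$ the root would not contain $p_2$, contradicting stability. We therefore obtain a morphism $\Phi$ from $W$ to a weighted projective space, and a multiple of $\psi$ is the pullback under $\Phi$ of an ample class. The point $\Phi(f)$ depends only on the map $f|_{C_0}$ together with the positions and classes of the tails, up to affine reparametrization.

On $W^\circ$ the point $\Phi(f)$ determines $f$ up to reparametrization, and $p_2$ lies in the finite set $f^{-1}(B)$. Thus $\Phi$ is quasi-finite on $W^\circ$, and $\psi^a\cdot\overline{W_i}>0$. By \eqref{eq:zeta} it remains to prove that $\dim\Phi(W\setminus W^\circ)<a$. We may fix the classes of the root and of the tails, and which of them contains $p_2$.

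First suppose that the root has degree $d_0>0$. Let $e$ be the degree of the tail containing $p_2$, with $e=0$ if $p_2\in C_0$. Let $e_1,\dots,e_r$ be the degrees of the other tails, so that $d=d_0+e+\sum e_i$. Choose the coordinate on the root so that $p_2$, or the tail containing it, lies over $0$. Then $f|_{C_0}(0)\in V_e(B)$. By (3), the root depends on at most $d_0-\codim V_e(B)-1$ parameters modulo scaling.

The position of the $i$-th remaining tail adds at most $e_i-1$ parameters. This is clear if $e_i\geq2$. If $e_i=1$, the tail is attached at a point which maps into the union of the rational curves of degree one. That union is closed and misses $x$, so only finitely many positions are possible. Altogether the image under $\Phi$ has dimension at most
$$d-e-\codim V_e(B)-1-r.$$
If $e=0$, then $r\geq1$ and this number is $a-r$. If $e\geq1$, then $\codim V_e(B)\geq c-e+1$ by \eqref{eq:noexcess}, and it is at most $a-1$.

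Now suppose that the root is contracted. Every tail passes through $x$, so has degree at least $2$ by (1). The tail containing $p_2$ has a degree $e$ with $x\in V_e(B)$. By (2) we get $V_e(B)=X$, and so $e\geq c+1$ by \eqref{eq:noexcess}. Hence the number $r'$ of tails satisfies $2\leq r'\leq 1+a/2$. Only their positions modulo the affine group matter, so the image has dimension at most $r'-2<a$.
\end{proof}

A single point need not satisfy \eqref{eq:noexcess}. The next proposition enlarges it to a subvariety which does, at a cost in degree that is repaid in dimension.

\begin{proposition}\label{prop:trees}
Let $y\in X$ be any point and let $M$ be a nonzero effective $\QQ$-divisor. Then there is a tree through $y$ of degree at most $n+1$ which has a component $C$ with $M\cdot C\neq0$.
\end{proposition}

\begin{proof}
Suppose not. We may assume that $M$ is integral. Let $j\geq0$ be the largest integer maximizing $\dim V_j(y)-j$. Let $B$ be a component of $V_j(y)$ of maximal dimension and put $c=\codim B$. Comparison with $j=0$ gives $j\leq\dim B=n-c$. For $e\geq1$ we have $V_e(B)\subset V_{j+e}(y)$, so the choice of $j$ gives \eqref{eq:noexcess}.

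We claim that $M|_B$ is numerically trivial. Consider the proper family of two-pointed trees of degree at most $j$ whose first point maps to $y$. The pullback of $\OO_X(M)$ to the universal curve has degree zero on every component of every fiber. The fibers have genus zero, so this line bundle is pulled back from the base. Thus $\ev_2^*\OO_X(M)\cong\ev_1^*\OO_X(M)$ is trivial, which proves the claim. It follows that $c\geq1$. By pulling back to a resolution of $B$, it also follows that $M\cup[B]=0$ in $H^*(X,\QQ)$.

By \cite[IV.3.9]{Kollar} there is a very free rational curve through a point of $B$, a point of $M$, and a point outside $M$. Its class $\beta$ satisfies $M\cdot\beta>0$. After composing with a double cover we may assume that $a=L\cdot\beta-c-1\geq1$. Let $\{\phi_i\}$ and $\{\phi^i\}$ be dual homogeneous bases of the even cohomology of $X$. The divisor equation and the topological recursion relation give
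\begin{align*}
(M\cdot\beta)\,\langle\tau_a(\pt),[B]\rangle_\beta
&=\langle\tau_a(\pt),[B],M\rangle_\beta\\
&=\sum_{\gamma\neq\beta}\sum_i\langle\tau_{a-1}(\pt),\phi_i\rangle_{\beta-\gamma}\,\langle\phi^i,[B],M\rangle_\gamma .
\end{align*}
The left side is positive by Lemma \ref{lem:positive}, so $\langle\phi^i,[B],M\rangle_\gamma\neq0$ for some $i$ and $\gamma$.

As $M\cup[B]=0$, we have $\gamma\neq0$. The divisor equation then gives $M\cdot\gamma\neq0$, and some tree of class $\gamma$ meets $B$. The virtual dimension of $\Mbar_{0,3}(X,\gamma)$ is $L\cdot\gamma+n$, while the three insertions have total codimension at most $n+c+1$. Hence $L\cdot\gamma\leq c+1$. Joining this tree to $y$ by a tree of degree at most $j$ gives a tree of degree at most $j+c+1\leq n+1$. One of its components has nonzero intersection with $M$, a contradiction.
\end{proof}

\section{Upper bounds: from trees to Betti numbers}

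In this section we prove the upper bound in Theorem \ref{theo:main}, as well as Theorems \ref{theo:toric} and \ref{theo:KE}.

By \cite{AS95} the divisor $\frac{n(n+1)}{2}L$ is basepoint free. Kodaira vanishing and Castelnuovo--Mumford regularity \cite[Example 1.8.22]{Lazarsfeld04} then show that $H=mL$ is very ample for $m=n(n+1)^2/2$. We put
$$\kappa=nm,\qquad A=(n+1)^{4n+4},$$
so that $\kappa\geq2$ and $\kappa^{n+1}<A$.

\begin{lemma}\label{lem:mult}
Let $G$ be an effective $\QQ$-divisor, let $C\subset X$ be an integral curve of degree $e$, and let $p\in C$. Then
$$0\leq\mult_pG\leq G\cdot C+\kappa e\,\mult_CG.$$
\end{lemma}

\begin{proof}
We may assume that $G$ is the divisor of a section $s$. Put $\mu=\mult_CG$. The bundle $\Omega_X^{n-1}(nH)\cong T_X((\kappa-1)L)$ is globally generated, being a quotient of the corresponding bundle on projective space. Thus $\Sym^\mu\Omega_X$ is a subbundle of a direct sum of copies of $\OO_X(\mu(\kappa-1)L)$.

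The $\mu$-jet of $s$ along $C$ is a nonzero section of $\Sym^\mu\Omega_X(G)|_C$. On the normalization of $C$ it vanishes to order at least $\mult_pG-\mu$ at a point over $p$. Therefore $\mult_pG-\mu\leq G\cdot C+\mu(\kappa-1)e$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:threshold}
Let $M$ be a pseudo-effective Cartier divisor with $M\not\equiv0$. Then there is a movable curve class $\gamma$ with $M\cdot\gamma=1$ and $L\cdot\gamma\leq A$.
\end{lemma}

\begin{proof}
By the duality of \cite{BDPP13}, it suffices to show that $L-AM$ is not pseudo-effective. Suppose that it is. Pseudo-effective rational classes on $X$ are effective \cite[Corollary 1.3.2]{BCHM10}, so there are effective $\QQ$-divisors $M'\equiv M$ and $D'\equiv L-AM$. Put $D=AM'+D'\equiv L$ and choose a point $y$ outside the support of $D$.

Proposition \ref{prop:trees} gives integral curves $C_1,\dots,C_r$ such that $y\in C_1$, consecutive curves meet, $M\cdot C_r\neq0$, and the degrees $e_i$ have sum at most $n+1$. Let $\mu_i=\mult_{C_i}D$, so that $\mu_1=0$. Lemma \ref{lem:mult} at a point of $C_i\cap C_{i+1}$ gives
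$$\mu_{i+1}+1\leq e_i+\kappa e_i\mu_i+1\leq\kappa^{e_i}(\mu_i+1).$$

The number $M\cdot C_r$ is a nonzero integer. If it is negative, Lemma \ref{lem:mult} for $AM'$ gives $A\leq\kappa e_r\mu_r$. If it is positive, Lemma \ref{lem:mult} for $D'$ gives $A\leq e_r+\kappa e_r\mu_r$. In both cases $A\leq\kappa^{e_r}(\mu_r+1)\leq\kappa^{n+1}$, a contradiction.
\end{proof}

The next proposition applies this lemma to only $n$ divisors. This avoids any dependence on the Picard number.

\begin{proposition}\label{prop:degree}
We have $L^n\leq(n+1)^{7n^2}$.
\end{proposition}

\begin{proof}
Since $-K_X$ is nef, every torsion-free quotient of $T_X$ has nonnegative degree on every movable curve class \cite[Theorem 1.4]{Ou23}. Hence $c_1(Q)$ is pseudo-effective for every coherent quotient $Q$ of $T_X$. If $Q$ is torsion-free and nonzero, then $c_1(Q)\not\equiv0$, because $Q$ is ample on a general very free curve.

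We construct movable classes $\alpha_0=0,\alpha_1,\dots,\alpha_n$ with $L\cdot\alpha_j\leq jA$, such that
\begin{equation}\label{eq:quotients}
c_1(Q)\cdot\alpha_j\geq2^{-j}\quad\text{for every torsion-free quotient $Q$ of $T_X$ of rank $>n-j$.}
\end{equation}
Given $\alpha_j$ with $j<n$, at most one torsion-free quotient of rank $n-j$ has $\alpha_j$-degree less than $2^{-j-1}$. Indeed, suppose that $T_X/F$ and $T_X/F'$ are two distinct such quotients. Then $T_X/(F\cap F')$ is torsion-free of larger rank, and
$$c_1(T_X/(F\cap F'))=c_1(T_X/F)+c_1(T_X/F')-c_1(T_X/(F+F'))$$
has $\alpha_j$-degree less than $2^{-j}$. This contradicts \eqref{eq:quotients}. If there is such a quotient $Q$, apply Lemma \ref{lem:threshold} to $c_1(Q)$ and set $\alpha_{j+1}=\alpha_j+\gamma$. Otherwise set $\alpha_{j+1}=\alpha_j$.

With respect to $\alpha=\alpha_n$, the minimal slope of $T_X$ is at least $\epsilon=2^{-n}/n$. Maximal slopes with respect to a movable class add under tensor products \cite[Theorem 4.2]{GKP16}. So every nonzero subsheaf of $\Sym^j\Omega_X$ has slope at most $-j\epsilon$.

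Fix $k>0$ and filter the trivial bundle $H^0(X,kL)\otimes\OO_X$ by the kernels of its maps to the jet bundles of $kL$. The filtration is finite, and its $j$-th graded piece is a subsheaf of $\Sym^j\Omega_X(kL)$. Let $r_j\leq\binom{j+n-1}{n-1}$ be its rank. The first Chern classes of the pieces sum to zero, so
$$0\leq\sum_jr_j\,(knA-j\epsilon).$$
Put $\sigma=nA/\epsilon=n^22^nA$. The average of $j$ with weights $r_j$ is at most $k\sigma$, so at least half of the total rank lies in the range $j\leq2k\sigma$. Thus $h^0(X,kL)\leq2\binom{2k\sigma+n}{n}$. Letting $k\to\infty$ gives $L^n\leq2(2\sigma)^n\leq(4\sigma)^n$. Finally, $4\sigma\leq(n+1)^{7n}$ for $n\geq3$.
\end{proof}

The passage from degrees to Betti numbers is a classical use of Lefschetz pencils.

\begin{lemma}\label{lem:betti}
We have $b(X)\leq(n+1)^{6n}L^n$.
\end{lemma}

\begin{proof}
Let $X=X_n\supset\cdots\supset X_0$ be successive general sections by members of $|H|$. Let $\chi_k$ be the topological Euler characteristic of $X_k$, with $\chi_{-1}=\chi_{-2}=0$. The first jet bundle $J_k$ of $H|_{X_k}$ is globally generated, and $c_1(J_k)=((n+1)H-L)|_{X_k}$. By the class formula \cite{Katz73},
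$$c_k(J_k)=(-1)^k(\chi_k-2\chi_{k-1}+\chi_{k-2}).$$
By \cite[Corollary 2.6]{DPS94} we have $0\leq c_k(J_k)\leq c_1(J_k)^k\leq(n+1)^nH^n$. Summing twice gives $|\chi_k|\leq(n+1)^{n+2}H^n$.

By the Lefschetz hyperplane theorem and Poincar\'e duality, the Betti numbers of $X_k$ other than $b_k$ sum to at most $2b(X_{k-1})$. Hence $b(X_k)\leq|\chi_k|+4b(X_{k-1})$, and so
$$b(X)\leq4^{n+1}(n+1)^{n+2}m^nL^n\leq(n+1)^{5n+3}L^n\leq(n+1)^{6n}L^n.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:KE}]
If $X$ is K\"ahler--Einstein, then $L^n\leq(n+1)^n$ by \cite{Fujita18}. If $X$ has Picard number one, then $L^n\leq(n(n+1))^n$ by \cite[V.2]{Kollar}. In both cases Lemma \ref{lem:betti} gives the bound. The Fermat hypersurface of degree $n+1$ in $\PP^{n+1}$ has Picard number one, is K\"ahler--Einstein \cite{Tian87}, and has $b_n\geq(n-1)n^n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:toric}]
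The variety $Z$ is Fano, and
$$(-K_X)^n=\Big(-K_Z-\sum E_i\Big)^n\cdot\prod E_i\leq(-K_Z)^N.$$
By Lemma \ref{lem:betti} it suffices to show that $(-K_Z)^N\leq N!\,8^{N^2}$.

The fan of $Z$ has at most $3N$ rays \cite{Casagrande06}, so it has at most $8^N$ maximal cones. The convex hull $\Delta$ of the primitive ray generators therefore has normalized volume at most $8^N$. Let $v$ be a ray generator. Write $-v=\sum c_iv_i$ with $c_i\geq0$, where $v_1,\dots,v_N$ generate a maximal cone. The simplex with vertices $v,v_1,\dots,v_N$ lies in $\Delta$ and has normalized volume $1+\sum c_i$. Thus $1+\sum c_i\leq8^N$.

On the polytope of $-K_Z$, every ray generator takes values at least $-1$. So $v$ takes values in $[-1,\sum c_i]$, an interval of length at most $8^N$. Applying this to the generators of one maximal cone places the polytope in a cube of side $8^N$. This gives the required bound.
\end{proof}

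\section{Lower bounds: hypersurfaces in towers}

In this section we construct the examples and complete the proof of Theorem \ref{theo:main}. Let $Y_1=\PP^3$, with hyperplane class $\xi_1$. For $j\geq2$ let
$$Y_j=\PP_{Y_{j-1}}\big(\OO^{\oplus3}\oplus\OO(3\xi_{j-1})\big)$$
be the bundle of rank one quotients, with tautological class $\xi_j$. We use the same symbols for pullbacks. Each $Y_r$ is a smooth projective toric variety of dimension $3r$, and each $\xi_j$ is basepoint free.

\begin{proposition}\label{prop:example}
For $r\geq1$, a general member $X\in|3\xi_r|$ is a Fano manifold of dimension $3r-1$ with
$$b_{3r-1}(X)\geq\tfrac1{16}\cdot3^{3r(r+1)/2}.$$
\end{proposition}

\begin{proof}
Let $S_r$ be the polynomial ring with four variables of weight $1$ and three variables of weight $3^{j-1}$ for each $2\leq j\leq r$. The section ring of $\xi_j$ is obtained from the section ring of $3\xi_{j-1}$ by adjoining three variables of degree one. By induction, the section ring of $\xi_r$ is the Veronese subring of $S_r$ of order $3^{r-1}$. Thus $\xi_r$ defines a birational morphism from $Y_r$ onto the weighted projective space $\Proj S_r$. The hypersurface $X$ is the preimage of a general hypersurface $X'$ of degree $d=3^r$.

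By Bertini's theorem $X$ is smooth and connected. The relative canonical class of $Y_j\to Y_{j-1}$ is $-4\xi_j+3\xi_{j-1}$, so
$$-K_{Y_r}=\xi_1+\cdots+\xi_{r-1}+4\xi_r,\qquad -K_X=(\xi_1+\cdots+\xi_r)|_X.$$
Each $\xi_j$ is basepoint free and is relatively ample over the previous stage of the tower. So $\sum\xi_j$ is basepoint free and positive on every curve, and hence ample. Therefore $X$ is Fano.

Every weight $w_i$ of $S_r$ divides $d$, so $X'$ is quasi-smooth. Its rational cohomology is pure, and thus injects into that of $X$. By \cite{Steenbrink77} (see also \cite[\S4.3]{Dolgachev82}), the primitive middle cohomology of $X'$ is the part of the Jacobian ring in degrees congruent to $-\sum w_i$ modulo $d$. The Jacobian ring has the same Hilbert series as that of the Fermat polynomial. Hence the primitive Betti number is the number of integer tuples $(a_i)$ with
$$0<a_i<d/w_i,\qquad\sum a_iw_i\equiv0\pmod d.$$
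Single out two variables of weight one and choose the other entries freely. There are then at least $d-2$ ways to choose the last two entries. Therefore
$$b_{3r-1}(X)\geq\frac{d-2}{d-1}\prod_{j=1}^r(3^j-1)^3.$$
The first factor is at least $\frac12$, and $\prod_j(1-3^{-j})\geq1-\sum_j3^{-j}\geq\frac12$. This proves the bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
Proposition \ref{prop:degree} and Lemma \ref{lem:betti} give
$$b(X)\leq(n+1)^{7n^2+6n}\leq(n+1)^{9n^2}.$$
For the lower bound, write $n=3r-1+i$ with $i\in\{0,1,2\}$. Take the product of $\PP^i$ with the manifold of Proposition \ref{prop:example}. It is a Fano hypersurface in $Y_r\times\PP^i$. Since $3r\geq n-1$,
$$\frac{3r(r+1)}{2}\geq\frac{(n-1)(n+2)}{6}\geq\frac{n^2}{6},$$
so its total Betti number is at least $\frac1{16}\cdot3^{n^2/6}$.
\end{proof}

\end{document}
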